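\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Nexc}{N_{\mathrm{exc}}}
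\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}

\title{The van der Waerden bound for the 27 lines on a cubic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Galois group of the 27 lines on a smooth cubic surface over $\bQ$ is a subgroup of $W(E_6)$, and for almost all surfaces it is the whole group. O'Dorney recently conjectured, in analogy with van der Waerden's conjecture for polynomials, that only $O(H^{19})$ of the integral cubic forms of height at most $H$ are exceptions. We prove this conjecture, with the stronger bound $O(H^{19-1/38})$. We obtain the same saving for every finite \'etale cover of the moduli stack of smooth hypersurfaces of degree at least 3 and dimension at least 2. In particular, the thin sets defined by these covers satisfy the bound proposed by Serre. The main new ingredient is an estimate for exponential sums attached to the discriminant and one of its translates, which comes from an explicit construction of vector fields at infinity.
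\end{abstract}
\maketitle

\section{Introduction}

The equation of the 27 lines on a cubic surface was one of the first geometric examples in Galois theory. Its generic Galois group is the Weyl group $W(E_6)$, a fact which goes back to Jordan, see \cite{Har79}. By Hilbert's irreducibility theorem, almost every cubic surface over $\bQ$ has the same Galois group, and one can ask how many surfaces do not.

Define the height of an integral form to be the largest absolute value of its coefficients. Let $\Nexc(H)$ be the number of integral cubic forms in four variables, of height at most $H$, which define a smooth surface whose lines have Galois group smaller than $W(E_6)$. The total number of forms is of order $H^{20}$. O'Dorney proved an upper bound for $\Nexc(H)$ with exponent $19+1/21$ \cite[Theorem 1.1]{OD26}, and conjectured that $\Nexc(H) \ll H^{19}$ \cite[Conjecture 8.1]{OD26}. In this article we prove the conjecture, with a power to spare.

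\begin{theorem}[Theorem \ref{thm:cubic}] \label{thm:cubic_intro}
We have $\Nexc(H) \ll H^{19-1/38}$.
\end{theorem}

This is a special case of a result on hypersurfaces, for which we need some notation. Fix $d \geq 3$ and $r \geq 4$. Let $V$ be the space of forms of degree $d$ in $x_1,\ldots,x_r$, and let $n = \dim V \geq 20$. Write $\Delta \subset V$ for the discriminant hypersurface and $U = V \setminus \Delta$. The group $G = \bG_m \times \GL_r$ acts on $U$ by $f \mapsto \lambda f \circ g$. A \emph{level cover} is a finite \'etale morphism $\pi : Y \to U$ over $\bQ$, together with a lift of the action of $G$ to $Y$. For example, every finite \'etale cover of the moduli stack of smooth hypersurfaces pulls back to a level cover.

\begin{theorem}[Theorem \ref{thm:thin}] \label{thm:thin_intro}
Let $\pi : Y \to U$ be a level cover of degree at least $2$, with $Y$ connected. Then the number of integral forms of height at most $H$ in $\pi(Y(\bQ))$ is $O_Y(H^{n-1-1/38})$.
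\end{theorem}

Besides the 27 lines, Theorem \ref{thm:thin_intro} applies to Galois representations. For $f \in U(\bQ)$, let $X_f \subset \bP^{r-1}$ be the corresponding hypersurface over $\overline{\bQ}$. For $m \geq 1$, let $\Gamma_m$ be the monodromy group of $\pi_1(U_{\bQ})$ acting on $H^{r-2}(X_f,\bZ/m)$. For instance, $\Gamma_m = \GSp_{10}(\bF_m)$ for cubic threefolds and odd primes $m$, as follows from \cite{Bea86}.

\begin{corollary}[Corollary \ref{cor:cohomology}] \label{cor:cohomology_intro}
For all but $O_{d,r,m}(H^{n-1-1/38})$ integral forms $f$ of height at most $H$, the hypersurface $X_f$ is smooth and $\Gal(\overline{\bQ}/\bQ)$ acts on $H^{r-2}(X_f,\bZ/m)$ with image $\Gamma_m$.
\end{corollary}

Cubic surfaces containing a fixed rational line show that $\Nexc(H) \gg H^{16}$. O'Dorney also conjectures that $16$ is the true exponent \cite[Conjecture 8.2]{OD26}. We do not prove this stronger conjecture.

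\subsection{Context}

Van der Waerden's conjecture, proved by Bhargava \cite{Bha25}, implies that the proportion of integral polynomials of fixed degree at least 3 and height at most $H$ whose Galois group is not the full symmetric group is $O(1/H)$. For a general finite cover of an open subset of $\bA^n$, the large sieve bounds the number of exceptional points by $H^{n-1/2}\log H$ \cite{Coh81,Ser97}. Serre asked whether, for covers of projective space, this can be improved to $H^{n-1}$ times a power of $\log H$ \cite{Ser97}. Buggenhout, Cluckers, Salberger, Santens, and Vermeulen gave a positive answer for covers of degree at least 4 \cite{BCSSV25}. Double covers are not included in their answer, and they are the essential case for the 27 lines. Indeed, O'Dorney reduces his conjecture to the subgroup of index 2 in $W(E_6)$ \cite[Proposition 3.1]{OD26}, which corresponds to a double cover branched along $\Delta$.

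Heath-Brown's square sieve \cite{HB84} and its generalizations lead to the exponent $n-1+1/(n+1)$ for large classes of covers, see \cite{Mun09,BP24,BPW25}. For $n=20$ this is the exponent in \cite{OD26}. Heath-Brown and Pierce reached and passed the exponent $n-1$ for cyclic covers in sufficiently many variables with a \emph{nonsingular} branch divisor \cite{HBP12}. They sieve by products of two primes of different sizes and apply the $q$-analogue of van der Corput's method, following \cite{Pie06}. Our sieve is theirs. However, it requires cancellation in exponential sums ramified along the branch divisor and a translate of it, and their estimates do not apply to $\Delta$, which is singular in codimension one.

Our contribution is to prove enough cancellation in this singular setting. We use the uniformity and stratification results of Katz, Laumon, and Fouvry \cite{Kat80,KL85,FK01}. As in \cite{Kat99}, the size of a sum is controlled by the dimension of the support of certain vanishing cycles, and as in \cite{Par95,ST95}, the difficulty lies at infinity, where $\Delta$ and its translate come together. We control the vanishing cycles there by working along the strata of $\Delta$ of codimension at most 3. The point is that a form vanishing at the singular points of one hypersurface, multiplied by a form vanishing at those of another, is a tangent direction to both copies of the discriminant.

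\subsection{Outline}

Section \ref{sec:disc} describes the strata of small codimension in $\Delta$ and constructs the vector fields just mentioned. Section \ref{sec:sums} converts this geometry into estimates for exponential sums. Section \ref{sec:count} carries out the sieve and proves Theorems \ref{thm:cubic_intro} and \ref{thm:thin_intro} and Corollary \ref{cor:cohomology_intro}.

\section{The discriminant and its translates} \label{sec:disc}

This section contains the geometry needed for the exponential sums of Section \ref{sec:sums}. We work over $\bC$.

\subsection{Strata of small codimension}

\begin{notation}
Let $S_e$ be the space of forms of degree $e$, so that $V = S_d$. For $f \in V$, let $Z_f \subset \bP^{r-1}$ be the subscheme defined by the partial derivatives of $f$, and let $I_f(e) \subset S_e$ be the space of forms vanishing on $Z_f$. For $0 \leq j \leq 3$, let $V_j$ be the set of $f$ such that $Z_f$ is a finite curvilinear scheme of length $j$ and $\dim I_f(1) = r-j$. Let $V_4$ be the complement of $V_0 \cup \cdots \cup V_3$.
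\end{notation}

The sets $V_j$ are constructible and $G$-stable. A form outside $V_4$ has only singularities of types $A_1$, $A_2$, and $A_3$.

\begin{lemma} \label{lem:strata}
For $0 \leq j \leq 4$, the set $V_j$ has codimension at least $j$ in $V$.
\end{lemma}

\begin{proof}
We first show that for $j \leq 4$, the forms $f$ such that $Z_f$ contains a curvilinear scheme of length $j$ have codimension at least $j$. Fix a partition $j = \sum m_i$. Consider the variety of tuples $(f,(\gamma_i))$, where the $\gamma_i \in (\bC[u]/u^{m_i})^r$ parameterize a curvilinear scheme $Z \subset \bP^{r-1}$ of length $j$, and $\nabla f(\gamma_i) = 0$. Euler's formula gives $f(\gamma_i) = 0$. Hence a tangent vector $(\dot f,(\dot\gamma_i))$ satisfies
\[
0 = \dot f(\gamma_i) + \nabla f(\gamma_i) \cdot \dot\gamma_i = \dot f(\gamma_i),
\]
so $\dot f$ vanishes on $Z$. Since $j \leq d+1$, this imposes $j$ independent conditions on $\dot f$. The claim follows by generic smoothness, and it proves the lemma for $j \leq 3$.

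If $f \in V_4$, then at least one of the following holds.
\begin{enumerate}
\item $Z_f$ contains a curvilinear scheme of length 4.
\item $f$ has a singular point at which the affine Hessian has corank at least 2.
\item $Z_f$ is a scheme of length 3 contained in a line.
\end{enumerate}
We have treated (1). Case (2) imposes $r+3$ conditions at a given point of $\bP^{r-1}$, so it has codimension at least 4.

In case (3) we must have $d \geq 4$, since for $d=3$ the partial derivatives would vanish on the whole line. Suppose that $Z_f$ is supported at $m \leq 3$ points. The line and the scheme depend on $2(r-2)+m$ parameters. Take the line to be $x_3 = \cdots = x_r = 0$, and write
\[
f \equiv f_0(x_1,x_2) + \sum_{i \geq 3} x_i f_i(x_1,x_2) \mod (x_3,\ldots,x_r)^2.
\]
The $f_i$ with $i \geq 3$ vanish on $Z_f$, which gives $3(r-2)$ conditions. At a point where $Z_f$ has length $a$, the form $f_0$ vanishes to order at least $a+1$. This gives $\min(3+m,d+1) \geq m+2$ further conditions. The codimension is therefore at least $r \geq 4$.
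\end{proof}

\begin{lemma} \label{lem:extend}
Let $f_0 \in V \setminus V_4$, $e \geq 1$, and $g_0 \in I_{f_0}(e)$. There is a holomorphic map $f \mapsto g_f \in S_e$, defined near $f_0$, such that $g_{f_0} = g_0$ and $g_f$ vanishes at every singular point of $f$.
\end{lemma}

\begin{proof}
Choose an affine chart containing $Z_{f_0}$, and regard forms as polynomials on this chart. The singularities of $f_0$ are of type $A$, so near each of them $f_0$ lies in the ideal of its affine partial derivatives. Thus, on a small neighborhood $B$ of $Z_{f_0}$, the critical scheme of $f_0$ is $Z_{f_0}$.

The critical schemes in $B$ of the nearby polynomials $f$ are complete intersections, so they form a finite flat family. They contain all singular points of $f$ if $f$ is close enough to $f_0$. Restriction to them is a map from the trivial bundle with fiber $S_e$ to a vector bundle. It is surjective at $f_0$, because $Z_{f_0}$ imposes independent conditions on linear forms. Its kernel is therefore a subbundle near $f_0$, with fiber $I_{f_0}(e)$, and we extend $g_0$ to a section of the kernel.
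\end{proof}

\subsection{Vector fields at infinity}

Fix $h \in V$ and a nonzero linear functional $k \in V^*$.

\begin{definition} \label{def:regular}
A form $f_0 \in V$ is \emph{$(h,k)$-regular} if there is a holomorphic map $\xi$ from a neighborhood of $(f_0,0)$ in $V \times \bC$ to $V$ such that, for all $(f,s)$ in this neighborhood,
\begin{enumerate}
\item $k(\xi(f,s)) = 1$, and
\item $\xi(f,s)$ vanishes at every singular point of $f$ and of $f+sh$.
\end{enumerate}
\end{definition}

For nonzero vectors $y,z \in \bC^r$, let $k_{z,y} \in V^*$ be the directional derivative $f \mapsto \partial_y f(z)$.

\begin{definition} \label{def:special}
The pair $(h,k)$ is \emph{special} if $r=4$, $k = k_{z,y}$ for some $y,z$, and either
\begin{enumerate}
\item $y$ is proportional to $z$, or
\item $y$ is not proportional to $z$, and $h$ is singular at $z$.
\end{enumerate}
We use the same definition over $\overline{\bF}_p$ for $p>d$.
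\end{definition}

\begin{proposition} \label{prop:regular}
The forms in $\ker k$ which are not $(h,k)$-regular lie in a closed algebraic cone of codimension at least $c$ in $V$, where $c=4$ if $(h,k)$ is special, and $c=5$ otherwise.
\end{proposition}

\begin{proof}
Each irreducible component of the closure of $V_4$ is $G$-stable, so it is zero or spans the irreducible representation $V$. By Lemma \ref{lem:strata}, $V_4 \cap \ker k$ has codimension at least 5.

Let $f_0 \in V_j$ with $j \leq 3$, and suppose that $k(\ell g) \neq 0$ for some $\ell \in I_{f_0}(1)$ and $g \in I_{f_0}(d-1)$. Extend $\ell$ and $g$ by Lemma \ref{lem:extend}. Then
\[
\xi(f,s) = \frac{\ell_f \, g_{f+sh}}{k(\ell_f \, g_{f+sh})}
\]
shows that $f_0$ is regular. Hence every nonregular $f \in V_j$ satisfies
\begin{equation} \label{eq:annihilate}
k\bigl(I_f(1) \cdot I_f(d-1)\bigr) = 0.
\end{equation}

We count such forms as follows. If $C \subset S_1$ is a closed cone of codimension $\sigma$, then
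\begin{equation} \label{eq:codim}
\operatorname{codim}_V \{f \in V_j \mid I_f(1) \subset C\} \geq j + \sigma(r-j).
\end{equation}
Indeed, every basis of an $(r-j)$-dimensional subspace of $C$ lies in $C^{r-j}$, so these subspaces have codimension at least $\sigma(r-j)$ in the Grassmannian. The map $f \mapsto I_f(1)$ from $V_j$ to the Grassmannian is $G$-equivariant, so its fibers all have the same dimension. Now \eqref{eq:codim} follows from Lemma \ref{lem:strata}.

By \eqref{eq:annihilate}, we may apply this to
\[
C = \{\ell \in S_1 \mid k(\ell^2 S_{d-2}) = 0\}.
\]
Since $d$th powers span $V$, we have $\sigma \geq 1$. The bound \eqref{eq:codim} is always at least 4, and it is at least 5 unless $r=4$ and $\sigma=1$.

Assume then that $r=4$ and $\sigma=1$. The derivatives of order $d-2$ of the form $\ell \mapsto k(\ell^d)$ vanish on $C$. This form is therefore divisible by the $(d-1)$st power of the equation of a hypersurface. As $2(d-1)>d$, that equation is linear. So $k(\ell^d) = d\,\ell(z)^{d-1}\ell(y)$ for some $y,z$, that is, $k = k_{z,y}$. If $(h,k)$ is special we are done. Otherwise $y$ is not proportional to $z$, and $h$ is not singular at $z$. There are two kinds of forms left to consider.

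\begin{enumerate}
\item Suppose that $f \in V_j$ satisfies \eqref{eq:annihilate} and $z \notin Z_f$. Let $\ell \in I_f(1)$. Choose $m \in S_{d-2}$ with $m(z)=0$ and $\partial_y m(z) \neq 0$. Then $k(\ell^2m)=0$ gives $\ell(z)=0$. Since $Z_f$ imposes independent conditions on linear forms, its ideal sheaf is 2-regular, so there is $g \in I_f(d-1)$ with $g(z) \neq 0$. Then $k(\ell g)=0$ gives $\ell(y)=0$. Thus $I_f(1)$ lies in a fixed subspace of codimension 2, and \eqref{eq:codim} gives codimension at least $8-j \geq 5$.

\item The forms singular at $z$ make up a linear subspace of codimension 4. It suffices to show that a general member $f_0$ of it is regular. Such a form has a node at $z$ and no other singular point. Since $h$ is not singular at $z$, we can choose an affine chart containing $z$ in which the gradient $\nabla h(z)$ is nonzero. For $f$ near $f_0$, let $z(f)$ be the unique critical point of $f$ near $z$. It is the only possible singular point of $f$. The functionals
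\[
\alpha(g) = g(z(f)), \qquad \beta(g) = \frac{g(z(f+sh)) - g(z(f))}{s}
\]
on $V$ depend holomorphically on $(f,s)$. At $(f_0,0)$ they are $g(z)$ and $\nabla g(z) \cdot \eta$, where
\[
\eta = -\operatorname{Hess}_z(f_0)^{-1} \nabla h(z).
\]
In the same chart, $k(g) = a\,g(z) + \nabla g(z) \cdot y'$ with $a \in \bC$ and $y' \neq 0$. The Hessian of $f_0$ is a general symmetric matrix, so $\eta$ and $y'$ are linearly independent. Hence $\alpha$, $\beta$, $k$ are linearly independent near $(f_0,0)$. A holomorphic solution of $\alpha(\xi) = \beta(\xi) = 0$, $k(\xi)=1$ shows that $f_0$ is regular.
\end{enumerate}
All the sets we have excluded are constructible cones, so we may take the closure of their union.
\end{proof}

\section{Exponential sums} \label{sec:sums}

In this section we attach to a level cover a function $t_p$ on $V(\bF_p)$, and estimate its correlations with its translates and with additive characters. The result used in the sieve is Proposition \ref{prop:mean}.

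\subsection{The sifting functions} \label{sec:sifting}

Fix a level cover $\pi : Y \to U$ of degree $D \geq 2$, with $Y$ geometrically connected. Spread out $\pi$ and the action of $G$ over $\bZ[1/N]$. We will enlarge $N$ finitely many times, and $p$ always denotes a prime with $p>d$ and $p \nmid N$. Implied constants depend only on $d$, $r$, and $Y$. We give $V$ the coordinates defined by the monomial basis, and $V^*$ the dual coordinates.

\begin{notation}
For $f \in U(\bF_p)$, let $\nu_p(f)$ be the number of $\bF_p$-points of $\pi^{-1}(f)$. Put
\[
E_p = \{f \in U(\bF_p) \mid \nu_p(f)=0\}, \qquad \rho_p = p^{-n}\#E_p, \qquad t_p = \mathbf{1}_{E_p} - \rho_p.
\]
For $h \in V(\bF_p)$ and $k \in V^*(\bF_p)$, put
\[
A_p(h,k) = p^{-n} \sum_{f \in V(\bF_p)} t_p(f)\,t_p(f+h)\,\psi(k(f)), \qquad \psi(a) = e^{2\pi i a/p}.
\]
\end{notation}

The function $t_p$ is $G(\bF_p)$-invariant, has mean zero, and satisfies $\lvert t_p \rvert \leq 1$.

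\begin{lemma} \label{lem:density}
There is a number field $F$ such that $\rho_p \geq 1/(2D)$ for all large $p$ which split completely in $F$.
\end{lemma}

\begin{proof}
We use the argument of \cite{CC92}. Choose $F$ over which the geometric components of $Y \times_U Y$ are defined. There are at least two of them. By the Lang--Weil estimate \cite{LW54}, for $p$ split in $F$ we have $\sum \nu_p(f) = (1+o(1))p^n$ and $\sum \nu_p(f)^2 \geq (2+o(1))p^n$. Therefore
\[
-D\,\#E_p \leq \sum_{f \in U(\bF_p)} (\nu_p(f)-1)(D-\nu_p(f)) \leq (-1+o(1))p^n. \qedhere
\]
\end{proof}

\subsection{Nonzero frequencies}

By the degree of a closed set we mean the sum of the degrees of its geometric irreducible components.

\begin{theorem} \label{thm:sums}
Let $h \in V(\bF_p)$.
\begin{enumerate}
\item Let $k \neq 0$. Then $A_p(h,k) \ll p^{-2}$ if $(h,k)$ is special, and $A_p(h,k) \ll p^{-5/2}$ otherwise.
\item There are closed sets $\Sigma_0 \subset \cdots \subset \Sigma_n = V^*_{\overline{\bF}_p}$, depending on $h$, such that $\Sigma_j$ has dimension at most $j$ and degree $O(1)$, and $A_p(h,k) \ll p^{-(j+1)/2}$ for $k \notin \Sigma_j$.
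\end{enumerate}
\end{theorem}

\begin{proof}
Fix a prime $l$, and assume that $l \mid N$. On $U(\bF_p)$ we have
\[
\mathbf{1}_{E_p} = \prod_{i=1}^D (1-\nu_p/i).
\]
Hence $t_p$ is a linear combination, with bounded coefficients, of the trace functions of finitely many $l$-adic sheaves on $V_{\bZ[1/N]}$. These are the constant sheaf, and the extensions by zero of $(\pi_*\overline{\bQ}_l)^{\otimes a}$ for $0 \leq a \leq D$. All are pointwise pure of weight 0. Let $\cF,\cF'$ be two of them, and let $\cM_h$ be the tensor product of $\cF$ with the pullback of $\cF'$ under $f \mapsto f+h$. It suffices to prove the theorem with $t_p(f)t_p(f+h)$ replaced by the trace function of $\cM_h$.

\smallskip
\emph{Step 1: uniformity.} We recall the argument of \cite[Section 4.7]{Kat80} and \cite{KL85}. For a geometric point $(h,k)$ of $T = (V \times V^*)_{\bZ[1/N]}$, consider the sheaves $\cH^i = R^ik_!\cM_h$ on $\bA^1$, and define
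\begin{equation} \label{eq:betti}
b^i(h,k) = h^0_c(\cH^i) + h^0_c(\cH^{i-1}) + \rk \cH^{i-1} - \chi_c(\cH^{i-1}).
\end{equation}
Here $\rk$ is the generic rank, and cohomology is taken on $\bA^1$. By proper base change, the $\cH^i$ are the restrictions of constructible sheaves on $T \times \bA^1$. It follows that $b^i$ is a constructible function on $T$, and in particular it is bounded.

After enlarging $N$, we can partition $T$ into finitely many connected subschemes, smooth over $\bZ[1/N]$, over each of which these sheaves are lisse away from a divisor in $\bP^1$ which is finite \'etale over the base. Each piece has generic point of characteristic zero. By Abhyankar's lemma, the $\cH^i$ are tame at infinity for every geometric point of $T$.

\smallskip
\emph{Step 2: characteristic $p$.} Let $\cL_\psi$ be the Artin--Schreier sheaf. Since $\cH^i$ is tame at infinity, all the slopes of $\cH^i \otimes \cL_\psi$ at infinity equal 1. Hence $H^2_c(\cH^i \otimes \cL_\psi)=0$, and the Euler--Poincar\'e formula gives
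\[
\chi_c(\cH^i \otimes \cL_\psi) = \chi_c(\cH^i) - \rk \cH^i.
\]
Tensoring with $\cL_\psi$ does not change $h^0_c$. The Leray spectral sequence for $k$ has only two columns, and we conclude that
\begin{equation} \label{eq:betti_p}
b^i(h,k) = \dim H^i_c(V_{\overline{\bF}_p}, \cM_h \otimes k^*\cL_\psi).
\end{equation}
By the trace formula and Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{Del80}, if $b^i(h,k)=0$ for all $i > 2n-c$, then the normalized sum is $O(p^{-c/2})$.

The complex $\cM_h[n]$ is semiperverse, and the Fourier transform preserves semiperversity \cite{KL85}. By \eqref{eq:betti_p}, this says that
\[
\dim \{k \mid b^{2n-j}(h,k) \neq 0\} \leq j.
\]
For $j<n$, let $\Sigma_j$ be the closure of the set of $k$ such that $b^i(h,k) \neq 0$ for some $i \geq 2n-j$. It is the closure of a fiber of a fixed constructible subset of $T$, so its degree is bounded. This proves (2).

\smallskip
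\emph{Step 3: characteristic zero.} The special pairs form a constructible subset of $T$. So, after enlarging $N$ again, (1) will follow if we show that
\begin{equation} \label{eq:vanishing}
b^i(h,k) = 0 \quad \text{for } i > 2n-c
\end{equation}
at all complex points with $k \neq 0$, where $c$ is as in Proposition \ref{prop:regular}. We may work in the complex topology. Let
\[
X = \{([f:s],t) \in \bP(V \oplus \bC) \times \bA^1 \mid k(f) = ts\}.
\]
The open set $s \neq 0$ is identified with $V$, and the projection $X \to \bA^1$ is a proper extension of $k$. Extend $\cM_h$ by zero to $X$, and let $\Phi_t$ be its complex of vanishing cycles on the fiber $X_t$.

Let $\mathrm{sp}^i_t$ be the specialization map from the stalk of $\cH^i$ at $t$ to a nearby stalk. The long exact sequence of vanishing cycles gives
\[
\dim H^{i-1}(X_t,\Phi_t) = \dim \operatorname{coker} \mathrm{sp}^{i-1}_t + \dim \ker \mathrm{sp}^i_t.
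\]
Moreover,
\[
h^0_c(\cH^i) = \sum_t \dim\ker \mathrm{sp}^i_t, \qquad \rk \cH^i - \chi_c(\cH^i) = \sum_t (\rk \cH^i - \dim \cH^i_t).
\]
Comparing with \eqref{eq:betti}, we get $b^i(h,k) = \sum_t \dim H^{i-1}(X_t,\Phi_t)$.

Let $\sigma$ be the dimension of the closed support of $\Phi_t$. The complex $\Phi_t[n-1]$ is semiperverse, by the $t$-exactness of vanishing cycles \cite[Section 5.2]{Dim04}, so it has no cohomology in degrees above $\sigma$. Thus $H^{i-1}(X_t,\Phi_t)=0$ for $i > n+\sigma$. It remains to prove that $\sigma \leq n-c$.

\smallskip
\emph{Step 4: the support at infinity.} Let $f_0 \in \ker k$ be nonzero and $(h,k)$-regular. We claim that $\Phi_{t_0}$ vanishes near $([f_0:0],t_0)$ for every $t_0$. This can be checked on the $\bG_m$-torsor
\[
\widetilde X = \{(f,s,t) \mid (f,s) \neq (0,0),\ k(f)=ts\}
\]
over $X$. With $\xi$ as in Definition \ref{def:regular}, consider the vector field
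\[
\theta = \frac{\partial}{\partial t} + s\,\xi(f,s) \cdot \frac{\partial}{\partial f}
\]
near $(f_0,0,t_0)$ in $V \times \bC \times \bC$. It annihilates $s$ and $k(f)-ts$. The tangent hyperplane to $\Delta$ at a general point consists of the forms vanishing at the singular point \cite[Chapter 1]{GKZ94}. Therefore the flow of $\theta$ also preserves the hypersurfaces $\{f \in \Delta\}$ and $\{f+sh \in \Delta\}$.

The pullback of our sheaf to $\widetilde X$ is the extension by zero of a local system on an open set $\Omega$, whose complement is the union of $\{s=0\}$ and at most these two hypersurfaces. Since $\theta(t)=1$, the flow identifies $(\widetilde X,\Omega)$ locally with the product of its fiber over $t_0$ and a disc. The sheaf is then pulled back from the fiber, which proves the claim.

By Proposition \ref{prop:regular}, the support of $\Phi_t$ meets the hyperplane $s=0$ of the projective space $X_t$ in dimension at most $n-c-1$. Hence $\sigma \leq n-c$, and \eqref{eq:vanishing} follows.
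\end{proof}

\subsection{The zero frequency}

For $k=0$ we use the invariance of $t_p$, which reduces the problem to exponential sums over orbits of $G$ (cf. \cite{TT20}).

\begin{proposition} \label{prop:zero}
There are closed cones $B_1,B_2 \subset V_{\overline{\bF}_p}$ of degree $O(1)$, and of codimensions at least $4$ and $7$ respectively, such that
\[
A_p(h,0) \ll
\begin{cases}
p^{-2} & \text{if } h \notin B_1, \\
p^{-3/2} & \text{if } h \notin B_2, \\
p^{-1} & \text{if } h \neq 0.
\end{cases}
\]
\end{proposition}

\begin{proof}
Write $h' = h(x_1,\ldots,x_4,0,\ldots,0)$. In the space of forms of degree $d$ in four variables, let $B'_1$ be the reduction of the closure of the stratum $V_4$, and let $B'_2$ be the set of geometrically reducible forms, including zero. After enlarging $N$, Lemma \ref{lem:strata} shows that $B'_1$ has codimension at least 4, and the surfaces outside it have only singularities of types $A_1$, $A_2$, $A_3$. The largest component of $B'_2$ consists of the forms with a linear factor, and has codimension $\binom{d+2}{2}-3 \geq 7$. Let $B_i = \{h \mid h' \in B'_i\}$.

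Write $t_p(f) = \sum_{\phi \in V^*(\bF_p)} a_\phi \psi(\phi(f))$. Then $a_0=0$, $\sum \lvert a_\phi \rvert^2 \leq 1$, and
\[
A_p(h,0) = \sum_{\phi \neq 0} \lvert a_\phi \rvert^2 \psi(\phi(h)).
\]
The left side is unchanged when $h$ is replaced by $\lambda h \circ g$. Averaging over $G(\bF_p)$ replaces $\psi(\phi(h))$ by $(p\delta-1)/(p-1)$, where $\delta$ is the proportion of $g \in \GL_r(\bF_p)$ at which the form
\[
\Psi(g) = \phi(h \circ g)
\]
vanishes. So we must estimate $\delta - 1/p$, uniformly in $\phi \neq 0$.

Assume $h \neq 0$. Since $p>d$, there is a linear form $\ell$ over $\bF_p$ with $\phi(\ell^d) \neq 0$. On the matrices $g = z \otimes \ell$ we have
\begin{equation} \label{eq:rank_one}
\Psi(z \otimes \ell) = \phi(\ell^d)\,h(z).
\end{equation}
In particular the determinant does not divide $\Psi$. Hence $\delta = \delta' + O(p^{-2})$, where $\delta' \leq d/p$ is the proportion of zeros of $\Psi$ among all $r \times r$ matrices. This gives the third bound.

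By \eqref{eq:rank_one}, a nonzero multiple of $h'$ is the restriction of $\Psi$ to a linear subspace. If $h \notin B_2$, then $\Psi$ is absolutely irreducible, and the Lang--Weil estimate gives the second bound.

Now let $h \notin B_1$. We compute $\delta'$ as the average, over all linear maps $L : \bF_p^4 \to \bF_p^{r^2}$, of the proportion of points of $\bP^3(\bF_p)$ at which $\Psi \circ L$ vanishes. There is an $L$ with $\Psi \circ L \notin B'_1$, so this holds for all but a proportion $O(1/p)$ of the maps $L$. For such an $L$, the surface $\Psi \circ L = 0$ has only rational double points. Its $l$-adic cohomology satisfies Poincar\'e duality and has $H^1=0$, so it has $p^2+O(p)$ points. For any other $L$ with $\Psi \circ L \neq 0$, the proportion of zeros is $O(1/p)$. Finally, $\Psi \circ L = 0$ for a proportion at most $(d/p)^4$ of the maps, since $\Psi$ must then vanish on each column of $L$. Hence $\delta' = 1/p + O(p^{-2})$, which gives the first bound.
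\end{proof}

\subsection{A mean square estimate}

The bound for special pairs in Theorem \ref{thm:sums} is weaker, and we compensate by showing that few small frequencies are involved. Write $\lvert k \rvert$ for the largest absolute value of the coordinates of $k \in V^*(\bZ)$.

\begin{lemma} \label{lem:count}
Let $r=4$, $K \geq 1$, and $6K^3<p$. The number of $k \in V^*(\bZ)$ with $\lvert k \rvert \leq K$ whose reduction is of the form $k_{z,y}$ over $\overline{\bF}_p$ is $O(K^4)$. The number for which $y$ is proportional to $z$ is $O(K^{4/3})$.
\end{lemma}

\begin{proof}
We first reduce to $d=3$. Choose $i$ with $z_i \neq 0$, and put $k'(g) = k(x_i^{d-3}g)$ for cubic forms $g$. The coordinates of $k'$ are among those of $k$. Multiplication by $x_i^{d-3}$ is an isomorphism on values and on 1-jets at $z$. So the reduction of $k'$ has the same shape as that of $k$, it determines $z$, and together with $i$ it determines $k$.

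Let $d=3$, and regard $k$ as the symmetric tensor $(k(x_ax_bx_c)) \in (\bZ^4)^{\otimes 3}$. The associated $4 \times 16$ matrix has rank at most 2 modulo $p$, and rank 1 if $y$ is proportional to $z$. Its minors of size at most 3 are bounded by $6K^3<p$, so the same holds over $\bQ$.

A symmetric tensor of rank 1 is an integral multiple of $a^{\otimes 3}$, with $a \in \bZ^4$ primitive. The number of these is
\[
\ll \sum_{0 < \lvert a \rvert \leq K^{1/3}} K \lvert a \rvert^{-3} \ll K^{4/3}.
\]

If the rank is 2, then $k \in \Lambda^{\otimes 3}$ for a primitive sublattice $\Lambda \subset \bZ^4$ of rank 2. Choose a basis $a,b$ of $\Lambda$ with $\lVert a \rVert \leq \lVert b \rVert$ and $\lvert \langle a,b \rangle \rvert \leq \lVert a \rVert^2/2$. Suppose that $\lVert a \rVert \asymp A$ and $\lVert b \rVert \asymp B$, where $A \leq B$ are powers of 2. Given $a$, the vector $b$ lies in a slab of width $O(A)$, so there are $O(A^4 \cdot AB^3)$ such bases.

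Let $c_i \in \bZ$ be the coefficient in $k$ of a basis tensor with $i$ factors equal to $b$. Since the basis is reduced, $\lvert c_i \rvert A^{3-i}B^i \ll K$. Let $j \geq 1$ be the largest index with $c_j \neq 0$. Then $A^{3-j}B^j \ll K$, and the number of tensors is
\[
\ll A^5B^3 \prod_{i=0}^j \frac{K}{A^{3-i}B^i}.
\]
For $j=1$ this is $K^2B^2$, with $B \ll K/A^2$. For $j=2$ it is $K^3/A$, and for $j=3$ it is $K^4/(AB^3)$. In each case the sum over $A$ and $B$ is $O(K^4)$.
\end{proof}

A \emph{cube of side $R$} in $V(\bZ) = \bZ^n$ is a product of $n$ sets of $R$ consecutive integers.

\begin{proposition} \label{prop:mean}
Let $K \geq 1$, $6K^3<p$, and $1 \leq R \leq p$. For every cube $C$ of side $R$ and all $\lambda,\mu \in \bF_p^{\times}$, we have
\[
R^{-n}\sum_{h \in C} \sum_{\lvert k \rvert \leq K} \lvert A_p(\lambda h,\mu k) \rvert^2 \ll \cE(p,K,R),
\]
where
\[
\cE(p,K,R) = \frac{K^5}{p^5} + \frac{K^{4/3}}{p^4} + \frac{K^4}{R^4p^4} + \frac{1}{R^4p^3} + \frac{1}{R^7p^2} + \frac{1}{R^{20}}.
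\]
\end{proposition}

\begin{proof}
A closed set of dimension $j$ and bounded degree contains $O(M^j)$ points of any product of $n$ sets of size $M$. This standard estimate follows by induction on $j$, by slicing each component with coordinate hyperplanes. We use it in each of the following cases.

\begin{enumerate}
\item For a fixed $h$, consider the $k \neq 0$ for which $(\lambda h,\mu k)$ is not special. Apply part (1) of Theorem \ref{thm:sums} on $\Sigma_5$, and part (2) on $\Sigma_j \setminus \Sigma_{j-1}$ for $j \geq 6$. The sum over these $k$ is
\[
\ll \sum_{j=5}^n K^jp^{-j} \ll K^5p^{-5}.
\]

\item Each special pair contributes $O(p^{-4})$, and being special does not depend on $\lambda$ or $\mu$. By Lemma \ref{lem:count}, there are $O(R^nK^{4/3})$ pairs of the first type in Definition \ref{def:special}. For the second type there are $O(K^4)$ choices of $k$. Each determines the point $z$, and singularity at $z$ imposes 4 linear conditions on $h$. So there are $O(R^{n-4}K^4)$ such pairs. This gives the second and third terms.

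\item For $k=0$, Proposition \ref{prop:zero} and the bound $\lvert A_p(0,0) \rvert \leq 1$ show that the average over $h$ is
\[
\ll p^{-4} + R^{-4}p^{-3} + R^{-7}p^{-2} + R^{-n}.
\]
\end{enumerate}
Since $n \geq 20$, the proposition follows.
\end{proof}

\section{Hypersurfaces with exceptional Galois group} \label{sec:count}

We now combine Proposition \ref{prop:mean} with the sieve of Heath-Brown and Pierce \cite{HBP12} to bound the image of a level cover (Theorem \ref{thm:thin}). The statements about Galois groups follow in Section \ref{sec:galois}.

\subsection{The sieve}

\begin{notation}
Keep the setting of Section \ref{sec:sifting}. For large $H$, put
\[
P = H^{33/56}, \qquad Q = H^{7/16}, \qquad K = P^2/H = H^{5/28}, \qquad R = \lceil H/Q^2 \rceil = \lceil H^{1/8} \rceil.
\]
Fix a Schwartz function $w \geq 0$ on $\bR^n$, with $w \geq 1$ on $[-1,1]^n$, whose Fourier transform is supported in $[-1/8,1/8]^n$. A suitable multiple of the squared modulus of the Fourier transform of a narrow bump function will do. We regard each $t_p$ as a function on $V(\bZ)$.
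\end{notation}

\begin{lemma} \label{lem:vdc}
Let $p,p' \in [P,2P]$ be distinct primes, and let $m \in [Q^2,4Q^2]$ be an integer prime to $pp'$. Let $b$ be a function on $V(\bZ)$ which is periodic modulo $m$ and satisfies $\lvert b \rvert \leq 1$. Then
\[
S = \sum_{f \in V(\bZ)} w(f/H)\,t_p(f)\,t_{p'}(f)\,b(f) \ll H^{n-115/112}.
\]
\end{lemma}

\begin{proof}
Put $a = t_pt_{p'}$ and $w_y(x) = w(x)w(x+y)$. Split $S$ into residue classes modulo $m$ and apply the Cauchy--Schwarz inequality. This gives
\begin{align*}
\lvert S \rvert^2 &\leq m^n \sum_{c \bmod m} \Bigl( \sum_{f \equiv c} w(f/H)a(f) \Bigr)^2 \\
&= m^n \sum_{h \in V(\bZ)} \sum_{f \in V(\bZ)} w_{mh/H}(f/H)\,a(f)\,a(f+mh).
\end{align*}
The Fourier transform of $w_y$ is supported in $[-1/4,1/4]^n$, and is $O((1+\lvert y \rvert)^{-n-1})$. Apply Poisson summation modulo $pp'$ to the sum over $f$. Only frequencies with $\lvert k \rvert \leq pp'/(4H) \leq K$ occur. By the Chinese remainder theorem,
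\[
\lvert S \rvert^2 \ll m^nH^n \sum_h \Bigl(1+\frac{\lvert h \rvert}{R}\Bigr)^{-n-1} \sum_{\lvert k \rvert \leq K} \lvert A_p(mh,\mu k) \rvert \, \lvert A_{p'}(mh,\mu'k) \rvert,
\]
where $\mu p' \equiv 1 \bmod p$ and $\mu'p \equiv 1 \bmod p'$.

Bound the last product by the sum of the squares of its factors, and partition the range of $h$ into cubes of side $R$. Since $K^3 = H^{30/56}$, Proposition \ref{prop:mean} applies for large $H$. As $mR \ll H$, we obtain
\[
\lvert S \rvert^2 \ll H^{2n}\,\cE(P,K,R).
\]
The six terms of $\cE(P,K,R)$ are listed in Table \ref{tab:exponents}. Each is $O(H^{-115/56})$, which proves the lemma.
\end{proof}

\begin{table}[htpb]
\centering
\caption{The terms of $\cE(P,K,R)$, each of order $H^{-e/56}$.}
\label{tab:exponents}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
Term & Source & $e$ \\
\hline\hline
$K^5P^{-5}$ & pairs which are not special & $115$ \\
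$K^{4/3}P^{-4}$ & special pairs of the first type & $356/3$ \\
$K^4R^{-4}P^{-4}$ & special pairs of the second type & $120$ \\
$R^{-4}P^{-3}$ & $k=0$, $h \in B_1$ & $127$ \\
$R^{-7}P^{-2}$ & $k=0$, $h \in B_2$ & $115$ \\
$R^{-20}$ & $k=0$, $h=0$ & $140$ \\
\hline
\end{tabular}
\end{table}

\begin{theorem} \label{thm:thin}
Let $\pi : Y \to U$ be a level cover of degree at least $2$, with $Y$ connected. For $H \geq 2$, the number of integral forms of height at most $H$ in $\pi(Y(\bQ))$ is
\[
\ll_Y H^{n-1-3/112}(\log H)^2 \ll H^{n-1-1/38}.
\]
If $Y$ is geometrically connected, the same bound holds with the singular forms included in the count.
\end{theorem}

\begin{proof}
A connected variety with a rational point is geometrically connected, so we may assume that $Y$ is geometrically connected. Let $M$ be the number of integral forms of height at most $H$ which are singular or lie in $\pi(Y(\bQ))$.

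If $f$ is such a form, then its reduction does not lie in $E_p$. This is clear if the reduction is singular. Otherwise, since $\pi$ is finite, a rational point of $Y$ above $f$ reduces to an $\bF_p$-point above the reduction of $f$. Thus $t_p(f) = -\rho_p$.

Let $F$ be as in Lemma \ref{lem:density}. Let $\cP$ and $\cQ$ be the sets of primes in $[P,2P]$ and $[Q,2Q]$ which split completely in $F$. For large $H$ they are disjoint, and by the Chebotarev density theorem,
\[
\#\cP \gg P/\log H, \qquad \#\cQ \gg Q/\log H.
\]
By Lemma \ref{lem:density} and the inequality $t_p^2 \leq 1$,
\begin{align*}
M(\#\cP)^2(\#\cQ)^2 &\ll \sum_f w(f/H) \Bigl(\sum_{p \in \cP} t_p(f)\Bigr)^2 \Bigl(\sum_{q \in \cQ} t_q(f)\Bigr)^2 \\
&\leq \#\cP \sum_{q,q'} \sum_f w(f/H)\,t_q(f)\,t_{q'}(f) \\
&\quad + \sum_{p \neq p'} \sum_{q,q'} \sum_f w(f/H)\,t_p(f)\,t_{p'}(f)\,t_q(f)\,t_{q'}(f).
\end{align*}

In the first sum, the terms with $q \neq q'$ vanish. Indeed $qq'<H$, so only the zero frequency occurs in Poisson summation, and $t_qt_{q'}$ has mean zero. Each term with $q=q'$ is $O(H^n)$. In the second sum we apply Lemma \ref{lem:vdc} with $m=qq'$ and $b = t_qt_{q'}$. Therefore
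\[
M \ll \frac{H^n}{\#\cP\,\#\cQ} + H^{n-115/112}.
\]
The theorem follows, since $PQ = H^{115/112}$ and $3/112 > 1/38$.
\end{proof}

\begin{remark}
The proof gains over $H^{n-1}$ only if $K>R$. With the weaker estimate $A_p(h,k) \ll p^{-2}$ for all $k \neq 0$, the first term of $\cE$ would become $K^4P^{-4} = K^2H^{-2}$, and there would be no gain. This is why Proposition \ref{prop:regular} has to reach codimension 5.
\end{remark}

\subsection{Galois groups} \label{sec:galois}

\begin{proposition} \label{prop:galois}
Let $Y \to U$ be a connected level cover which is Galois with group $\Gamma$. The number of integral forms $f \in U(\bQ)$ of height at most $H$ whose decomposition group is a proper subgroup of $\Gamma$ is $O_Y(H^{n-1-1/38})$.
\end{proposition}

\begin{proof}
Since $G$ is geometrically connected, its action on $Y$ commutes with $\Gamma$. So for each proper subgroup $\Gamma' \subset \Gamma$, the quotient $Y/\Gamma'$ is a connected level cover of degree at least 2. If the decomposition group of $f$ is conjugate to $\Gamma'$, then $f$ lifts to a rational point of $Y/\Gamma'$. Apply Theorem \ref{thm:thin} to each of these finitely many covers.
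\end{proof}

\begin{theorem} \label{thm:cubic}
We have $\Nexc(H) \ll H^{19-1/38}$.
\end{theorem}

\begin{proof}
Take $d=3$ and $r=4$, so that $n=20$. Let $Y$ parameterize a smooth cubic form together with an incidence-preserving bijection from the abstract configuration of 27 lines to the lines on the surface. This is a level cover and a $W(E_6)$-torsor over $U$. It is connected, because the monodromy group of the lines is all of $W(E_6)$ \cite{Har79}. The decomposition group at $f$ is the Galois group of the lines on $X_f$, so Proposition \ref{prop:galois} gives the result.
\end{proof}

\begin{corollary} \label{cor:cohomology}
For all but $O_{d,r,m}(H^{n-1-1/38})$ integral forms $f$ of height at most $H$, the hypersurface $X_f$ is smooth and $\Gal(\overline{\bQ}/\bQ)$ acts on $H^{r-2}(X_f,\bZ/m)$ with image $\Gamma_m$.
\end{corollary}

\begin{proof}
The middle cohomology of the universal smooth hypersurface, with coefficients in $\bZ/m$, is a $G$-equivariant local system on $U$. A connected component of its scheme of trivializations is a Galois level cover with group $\Gamma_m$. Proposition \ref{prop:galois} therefore bounds the number of smooth exceptions.

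It remains to count singular forms. Since $d \geq 3$, the geometric monodromy on the integral middle cohomology is nontrivial \cite{Bea86}. Choose a prime $l$ modulo which it is nontrivial. Let $Y$ be the corresponding Galois level cover, with group $\Gamma_l$, and let $\Gamma^0 \neq 1$ be its geometric monodromy group. For primes $p$ split in the constant field of $Y$, put
\[
E_p = \{f \in U(\bF_p) \mid f \text{ does not lift to } Y(\bF_p)\}.
\]
By the Lang--Weil estimate, this set has density $1-1/\#\Gamma^0+o(1)$. In Sections \ref{sec:sums} and \ref{sec:count}, geometric connectedness was used only in Lemma \ref{lem:density}, to bound this density from below. The sieve in the proof of Theorem \ref{thm:thin} thus applies to $Y$, and bounds the number of singular forms by $O(H^{n-1-1/38})$.
\end{proof}

\end{document}
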